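\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Regular simplices inscribed in an arbitrary hypersurface]{Regular simplices inscribed in an arbitrary closed hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the boundary of every non-empty bounded open subset of $\mathbb R^n$, in particular every topologically embedded $(n-1)$-sphere, contains the vertices of a regular $n$-simplex; earlier results needed $n=2$ or some regularity of the boundary. The circumradius of the simplex can be made at least the inradius of the set, which is sharp. We also find five equidistant points in any metric compatible with the topology of $\mathbb R^5$, and explain what keeps the method from reaching simplices of every shape.
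\end{abstract}

\maketitle

\section{Introduction}

The following question is a relative of the square peg problem \cite{matschke2014}: Given a topologically embedded $(n-1)$-sphere in $\mathbb R^n$, can one find $n+1$ points on it that span a regular simplex?

The case $n=2$ was settled by Meyerson \cite{meyerson1980}, and Nielsen \cite{nielsen1992} showed that the vertices of the inscribed triangles of any given shape are dense in the curve. In higher dimensions Gromov \cite{gromov1969} inscribed a homothetic copy of any simplex in any $C^1$-smooth sphere, see also \cite{hausmann2012,cdm2021}. As with the square peg, approximation does not remove the smoothness assumption, because the inscribed simplices may shrink to a point.

For merely continuous embeddings with $n\ge 3$ the best result we know is due to Blagojevi\'c and Ziegler \cite{bz2009}. On any topological $2$-sphere in $\mathbb R^3$, and in fact for any metric on $S^2$, they found four points such that two opposite edges have one length and the remaining four edges have one, possibly different, length. Here we answer the question in all dimensions:

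\begin{theorem}
\label{theorem:main}
Let $n\ge 2$ and let a bounded open set $U\subset\mathbb R^n$ contain an open ball of radius $R>0$. Then $\partial U$ contains the vertices of a regular $n$-simplex of circumradius at least $R$.
\end{theorem}

The bound is attained when $U$ is a ball. The theorem applies to every compact set with disconnected complement, since one may take a bounded component of the complement for $U$. By the Jordan--Brouwer theorem this includes all topologically embedded $(n-1)$-spheres, however wild.

The proof gives more shapes and also prescribes one vertex. Call a sequence $(v_0,\ldots,v_m)$ of affinely independent points a \emph{tower} if each $v_i$ is equidistant from $v_{i+1},\ldots,v_m$. Regular simplices, right pyramids of any height over them, and the corner $(0,e_1,\ldots,e_n)$ of a cube are towers.

\begin{theorem}
\label{theorem:tower}
Let $n\ge 2$, let $U\subset\mathbb R^n$ be bounded and open, let $B$ be a closed ball of radius $R>0$ whose interior lies in $U$, and let $a\in\partial B\cap\partial U$. Then every tower $(v_0,\ldots,v_n)$ has a similar copy in $\partial U$ with first vertex $a$ and circumradius at least $R$.
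\end{theorem}

Theorem~\ref{theorem:main} follows by enlarging the given ball concentrically until it touches $\partial U$. Doing the same with small balls near an arbitrary boundary point, we see that the vertices of inscribed regular simplices are dense in $\partial U$.

Our method has a parallel in the work of Akopyan, Avvakumov, and Karasev \cite{aak2018} on fair partitions. In place of a single equivariant obstruction they use a recursion. At each stage the partial solutions are recorded in a \emph{nice multivalued function}, a set separating the top of a cylinder from its bottom, and the separation property is all that passes to the next stage. We place the vertices one at a time in a similar way. The motion from a lowest to a highest point of a separating set is due to Yamabe and Yujob\^o \cite{yamabe1950}, and the touching ball is taken from the planar proofs.

The new point is the boundary condition. Our multivalued functions need not separate the top from the whole bottom, only from a spherical cap in it. We show that this weaker condition reproduces itself at every stage, and it is what keeps the simplex from shrinking.

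\subsection*{Organization of the paper}
In Section~\ref{section:plane} we recall the planar argument, translate the problem to a cylinder, and prove a separation lemma. Section~\ref{section:three} treats tetrahedra, where the construction is easy to picture. In Section~\ref{section:arbitrary} we reduce Theorem~\ref{theorem:tower} to Lemma~\ref{lemma:pinning}, whose proof occupies Section~\ref{section:lemma-proof}.

Appendix~\ref{section:size} deals with simplices of prescribed size. In Appendix~\ref{section:metrics} we turn to Soibelman's topological Borsuk problem, which motivated \cite{bz2009}, and raise the lower bound from $3$ to $5$ for $n\ge 5$. Appendix~\ref{section:shapes} concerns simplices of arbitrary shape, for which we have only a partial result.

\section{How the proof for $n=2$ works}
\label{section:plane}

\subsection{The planar argument}

Let a disk inside a Jordan curve $J$ touch it at $a$. Inscribe an equilateral triangle $av_1v_2$ in the disk and dilate it from $a$ until another vertex, say $v_1$, reaches $J$. Then slide $v_1$ along $J\setminus\{a\}$ to a point farthest from $a$, keeping the triangle equilateral. The vertex $v_2$ starts inside or on $J$ and finishes outside or on $J$, so at some moment it lies on $J$.

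In higher dimensions the last step has to be repeated. Knowing only that the remaining vertices start inside is then not enough: the first of them to reach the boundary may land on a small component of its admissible positions, along which it cannot travel far. We therefore keep a connected set inside, namely a cap through all the remaining vertices.

\subsection{Spheres, caps, and the cylinder}
\label{subsection:cylinder}

A \emph{sphere} $\Sigma$ will mean a round sphere of positive radius and of dimension at least $1$, and $O(\Sigma)$ is its isometry group. A \emph{cap} $D\subset\Sigma$ is cut off by a closed half-space of the affine hull of $\Sigma$ whose boundary hyperplane contains more than one point of $\Sigma$. Equivalently, it is a closed ball of radius in $(0,\pi)$ in the angular metric. Its boundary $\partial D$ in $\Sigma$ is the \emph{rim}. We use two standard facts.

\begin{itemize}
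\item[(S1)] The group $O(\Sigma)$ is transitive on the pairs formed by a cap of given radius and a point of its rim.
\item[(S2)] If $u\in\Sigma$, $g_0\in O(\Sigma)$, and $e(s)$ is a path in $\Sigma$ starting at $g_0u$, then there is a path $g_s$ in $O(\Sigma)$ starting at $g_0$ with $g_su=e(s)$. Indeed, $g\mapsto gu$ is a fiber bundle.
\end{itemize}

Take $U$, $B$, $a$ as in Theorem~\ref{theorem:tower}. Let $F$ equal $-\dist(\cdot,\partial U)$ on $U$ and $\dist(\cdot,\partial U)$ elsewhere. This function is continuous, vanishes exactly on $\partial U$, and is non-positive on $B$.

Apply a similarity so that the tower is inscribed in $\partial B$ with $v_0=a$. Let $\Sigma$ be the $(n-1)$-sphere centered at $a$ that passes through $v_1,\ldots,v_n$, and put $D=\Sigma\cap B$. Subtracting the equation of $\Sigma$ from the inequality defining $B$ gives a non-trivial affine inequality. Hence $D$ is a cap, and $v_1,\ldots,v_n$ lie on its rim. Define
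\[
\phi:\Sigma\times[0,1]\to\mathbb R,\qquad \phi(x,y)=F\bigl(a+(1+\Lambda y)(x-a)\bigr).
\]
Since $U$ is bounded, for a large constant $\Lambda>0$ we have
\begin{equation}
\label{equation:boundary}
\phi\le 0\ \text{ on } D\times\{0\},\qquad \phi\ge 0\ \text{ on }\Sigma\times\{1\}.
\end{equation}

\begin{claim}
\label{claim:reduction}
To prove Theorem~\ref{theorem:tower} it suffices to find $g\in O(\Sigma)$ and $y\in[0,1]$ with
\[
\phi(gv_1,y)=\dots=\phi(gv_n,y)=0.
\]
\end{claim}

\begin{proof}
Extend $g$ to an isometry of $\mathbb R^n$ fixing $a$, and compose it with the homothety centered at $a$ of ratio $1+\Lambda y\ge 1$. This similarity fixes $v_0=a$ and sends $v_1,\ldots,v_n$ to zeros of $F$.
\end{proof}

\subsection{A separation lemma}

We need to replace a separating set by a path-connected one. As in \cite[Section~3]{aak2018}, we do this by picking a component with non-zero intersection number, and as in \cite[Section~5]{aak2018} we return to a function by taking the signed distance.

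\begin{lemma}
\label{lemma:separation}
Let $N$ be a compact connected smooth manifold with boundary. Let $A_0,A_1\subset N$ be disjoint, non-empty, compact, and path-connected, with $\pi_1(A_1)\to\pi_1(N)$ surjective. Let $\phi:N\to\mathbb R$ be continuous, $\phi\le 0$ on $A_0$, and $\phi\ge 0$ on $A_1$. Then for every $\epsilon>0$ there is a continuous $\delta:N\to\mathbb R$, negative on $A_0$ and positive on $A_1$, whose zero set is path-connected and contained in $\{|\phi|<\epsilon\}$.
\end{lemma}

\begin{proof}
Take a continuous $\chi:N\to[-1,1]$ equal to $-1$ on $A_0$ and to $1$ on $A_1$. By smooth approximation and Sard's theorem there is a smooth $f$ within $\epsilon/4$ of $\phi+\epsilon\chi/2$ such that $0$ is a regular value of both $f$ and $f|_{\partial N}$. Then $f<0$ on $A_0$, $f>0$ on $A_1$, and $|\phi|<\epsilon$ on $f^{-1}(0)$. The set $f^{-1}(0)$ has finitely many components $M_j$. Each is a compact hypersurface transverse to $\partial N$ with $\partial M_j=M_j\cap\partial N$.

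A path with ends off $M_j$ has an intersection number with $M_j$ modulo $2$, which is additive and invariant under homotopies fixing the ends. Fix $b\in A_1$. Every loop at $b$ is homotopic to a loop in $A_1$, which misses $M_j$. So for $x\notin M_j$ the intersection number $i_j(x)$ of a path from $b$ to $x$ does not depend on the path. The function $i_j$ is locally constant on $N\setminus M_j$, so it is zero on $A_1$ and constant on $A_0$.

Along a transverse path from $b$ to $A_0$ the function $f$ changes sign an odd number of times. Therefore $i_j=1$ on $A_0$ for some $j$. For this $j$, and any Riemannian metric on $N$, put $\delta=(-1)^{i_j}\dist(\cdot,M_j)$ off $M_j$ and $\delta=0$ on $M_j$.
\end{proof}

\section{Proof for $n=3$}
\label{section:three}

For a tetrahedron $\Sigma$ is a $2$-sphere, and three vertices remain to be placed. We move $v_1$ along a separating surface in $\Sigma\times[0,1]$ towards its highest point. The vertices $v_2,v_3$ are then free to turn on a circle around $v_1$, and this circle sweeps out a two-dimensional cylinder, in which we repeat the procedure. The starting position comes from the following claim, stated for a sphere of any dimension for later use.

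\begin{claim}
\label{claim:touch}
Let $D$ be a cap in a sphere $\Sigma$ and let $u\in\partial D$. Let $\delta:\Sigma\times[0,1]\to\mathbb R$ be continuous, negative on $D\times\{0\}$, and have a zero. Then there are $g_0\in O(\Sigma)$ and $y_0\in[0,1]$ such that
\[
\delta(g_0u,y_0)=0\qquad\text{and}\qquad \delta\le 0\ \text{ on } g_0D\times\{y_0\}.
\]
\end{claim}

\begin{proof}[Deduction of the case $n=3$ from Claim~\ref{claim:touch}]
Apply Lemma~\ref{lemma:separation} to $\phi$ with $A_0=D\times\{0\}$ and $A_1=\Sigma\times\{1\}$, obtaining $\delta$ with zero set $M$. Take $g_0,y_0$ from the claim with $u=v_1$. Join $(g_0v_1,y_0)$ to a highest point of $M$ by a path in $M$, and write this path as $(g_sv_1,y(s))$, $s\in[0,1]$, using (S2).

Let $L\subset\Sigma$ be the circle around $v_1$ through $v_2$ and $v_3$. Then $L\cap D$ is an arc with ends $v_2,v_3$. The function $\psi(x,s)=\delta(g_sx,y(s))$ on $L\times[0,1]$ is non-positive on this arc for $s=0$. It is non-negative on all of $L$ for $s=1$, because $\delta>0$ above the highest level of $M$.

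Thus $\psi$ satisfies \eqref{equation:boundary} one dimension lower. Lemma~\ref{lemma:separation} with a tolerance $\epsilon'$ turns it into a function $\delta'$. The claim gives a position of the pair $v_2,v_3$ on one level of $L\times[0,1]$ with $\delta'=0$ at $v_2$ and $\delta'\le0$ at $v_3$. Move the pair so that $v_2$ travels along $\{\delta'=0\}$ to a highest point. At the end $\delta'\ge 0$ at $v_3$, so on the way $\delta'$ vanishes at both points.

Letting $\epsilon'\to0$, we get $s$ and $h\in O(\Sigma)$ fixing $v_1$ with $\psi(hv_2,s)=\psi(hv_3,s)=0$. Then $|\phi(g_shv_i,y(s))|<\epsilon$ for $i=1,2,3$. It remains to let $\epsilon\to 0$, use the compactness of $O(\Sigma)\times[0,1]$, and apply Claim~\ref{claim:reduction}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:touch}]
Let $y_0$ be the lowest level at which $\delta$ has a zero. By (S1) it is enough to find a cap congruent to $D$ on which $\delta(\cdot,y_0)\le 0$ and whose rim contains a zero of $\delta(\cdot,y_0)$.

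Suppose $y_0>0$. The connected set $\Sigma\times[0,y_0)$ has no zeros and contains $D\times\{0\}$, so $\delta\le 0$ on $\Sigma\times\{y_0\}$. Any cap congruent to $D$ with a zero on its rim will do.

Suppose $y_0=0$. Let $D$ have center $c$ and angular radius $\theta$. Let $z$ be a zero of $\delta(\cdot,0)$ nearest to $c$, at angular distance $\theta'\in(\theta,\pi]$. The open ball of radius $\theta'$ around $c$ is connected and has no zeros, so $\delta(\cdot,0)\le 0$ on the corresponding closed ball. On a shortest arc from $c$ to $z$ take the point $c'$ at distance $\theta$ from $z$. The cap of radius $\theta$ around $c'$ has $z$ on its rim, and it lies in that closed ball by the triangle inequality.
\end{proof}

\section{Proof for arbitrary $n$}
\label{section:arbitrary}

To iterate the construction we adapt the terminology of \cite[Section~4]{aak2018}. A \emph{multivalued function} on a sphere $\Sigma$ is given by a continuous $\phi:\Sigma\times[0,1]\to\mathbb R$, its values at $x$ being those $y$ for which $\phi(x,y)=0$.

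\begin{definition}
Let $D\subset\Sigma$ be a cap. A multivalued function $\phi$ is \emph{nice over $D$} if it satisfies \eqref{equation:boundary}. It is \emph{weakly nice over $D$} if $\phi\le0$ on $D\times\{0\}$ and $\phi\ge 0$ on $D'\times\{1\}$ for some cap $D'$ congruent to $D$.
\end{definition}

Unlike the functions in \cite{aak2018}, ours may have no values at all outside $D$. The weak version is only needed in Appendix~\ref{section:size}. The next lemma plays the role of \cite[Lemma~4.2]{aak2018}: it produces a new function for which one prescribed point is on the graph at every level.

\begin{lemma}
\label{lemma:pinning}
Let $D$ be a cap in a sphere $\Sigma$, let $u\in\partial D$, and let $\epsilon>0$. Assume that either $\phi$ is nice over $D$, or $\dim\Sigma\ge2$ and $\phi$ is weakly nice over $D$. Then there is a multivalued function $\psi$ on $\Sigma$ such that

i$)$ $\psi(u,s)=0$ for all $s\in[0,1]$;

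ii$)$ $\psi\le0$ on $D\times\{0\}$; in the first case $\psi\ge0$ on $\Sigma\times\{1\}$, and in the second case $\psi\ge 0$ on $h_1D\times\{1\}$ for some $h_1\in O(\Sigma)$ fixing $u$;

iii$)$ for every $s\in[0,1]$ there are $g_s\in O(\Sigma)$ and $y(s)\in[0,1]$ such that, for all $x\in\Sigma$,
\[
\psi(x,s)=0\quad\Longrightarrow\quad|\phi(g_sx,y(s))|<\epsilon.
\]
\end{lemma}

Repeated use of the lemma gives a relative form of the Yamabe--Yujob\^o theorem.

\begin{theorem}
\label{theorem:sphere}
Let a tower $(u_0,\ldots,u_m)$ lie on the rim of a cap $D$ in a $k$-dimensional sphere $\Sigma$. Assume that either $\phi$ is nice over $D$, or $m\le k-1$ and $\phi$ is weakly nice over $D$. Then there are $g\in O(\Sigma)$ and $y\in[0,1]$ with
\[
\phi(gu_0,y)=\dots=\phi(gu_m,y)=0.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:sphere} assuming Lemma~\ref{lemma:pinning}]
We use induction on $m$. For $m=0$, the function $\phi$ has a zero because the cylinder is connected, and $O(\Sigma)$ is transitive on $\Sigma$.

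Let $m\ge1$, so that $k\ge2$ in the weakly nice case. Apply the lemma with $u=u_0$. It suffices to find $s\in[0,1]$ and $h\in O(\Sigma)$ fixing $u_0$ such that
\begin{equation}
\label{equation:rest}
\psi(hu_1,s)=\dots=\psi(hu_m,s)=0.
\end{equation}
Indeed, (i) and (iii) then give $|\phi(g_shu_i,y(s))|<\epsilon$ for $i=0,\ldots,m$. As $\epsilon$ is arbitrary and $O(\Sigma)\times[0,1]$ is compact, an exact solution follows. Put
\[
L=\{x\in\Sigma:\ |x-u_0|=|u_1-u_0|\}.
\]
This is the orbit of $u_1$ under the stabilizer of $u_0$, and it contains $u_1,\ldots,u_m$ by the definition of a tower.

Suppose $m=1$. In the nice case $\psi(u_1,0)\le0\le\psi(u_1,1)$, which gives \eqref{equation:rest} with $h$ the identity. In the weakly nice case $\psi(u_1,0)\le0\le\psi(h_1u_1,1)$. Since $k\ge2$, the set $L\times[0,1]$ is connected, so it contains a zero of $\psi$, and \eqref{equation:rest} follows again.

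Suppose $m\ge2$. The rim spans a $k$-dimensional hyperplane $H$ of the affine hull of $\Sigma$, so $k\ge m\ge 2$. We have $L=\Sigma\cap P$ for a hyperplane $P$ not containing $u_0$. As $L$ contains the distinct points $u_1,u_2$, it is a $(k-1)$-dimensional sphere. Since $H$ contains $u_0,u_1,u_2$, the intersection $H\cap P$ is a hyperplane of $P$ through two points of $L$. Thus $D\cap L$ is a cap of $L$, and the tower $(u_1,\ldots,u_m)$ lies on its rim.

By (ii) the restriction of $\psi$ to $L\times[0,1]$ is nice over $D\cap L$ in the first case. In the second case it is weakly nice, because $h_1D\cap L=h_1(D\cap L)$, and we have $m-1\le\dim L-1$. The induction hypothesis gives $s$ and $h\in O(L)$ satisfying \eqref{equation:rest}. Every isometry of $L$ extends to an isometry of $\Sigma$ fixing $u_0$, which finishes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:tower}]
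The function $\phi$ of Section~\ref{subsection:cylinder} is nice over $D$, and the tower $(v_1,\ldots,v_n)$ lies on the rim of $D$. Apply Theorem~\ref{theorem:sphere} and Claim~\ref{claim:reduction}.
\end{proof}

\section{Proof of Lemma~\ref{lemma:pinning}}
\label{section:lemma-proof}

Put $N=\Sigma\times[0,1]$ and $A_0=D\times\{0\}$. In the nice case put $A_1=\Sigma\times\{1\}$, a deformation retract of $N$. In the weakly nice case put $A_1=D'\times\{1\}$; now $N$ is simply connected because $\dim\Sigma\ge2$. In both cases Lemma~\ref{lemma:separation} gives a function $\delta$, negative on $A_0$ and positive on $A_1$. Its zero set $M$ is non-empty, compact, path-connected, and contained in $\{|\phi|<\epsilon\}$.

Claim~\ref{claim:touch} provides $g_0$ and $y_0$ with
\begin{equation}
\label{equation:start}
(g_0u,y_0)\in M,\qquad\delta\le0\ \text{ on }g_0D\times\{y_0\}.
\end{equation}
This is the beginning of our path. Next we choose its end.

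\begin{claim}
\label{claim:end}
There are $g'\in O(\Sigma)$ and $y_1\in[0,1]$ with $(g'u,y_1)\in M$ such that $\delta\ge0$ on $\Sigma\times\{y_1\}$ in the nice case, and $\delta\ge0$ on $g'D\times\{y_1\}$ in the weakly nice case.
\end{claim}

\begin{proof}
In the nice case write a highest point of $M$ as $(g'u,y_1)$. Then $y_1<1$, and the connected set $\Sigma\times(y_1,1]$ misses $M$ and contains $A_1$. So $\delta$ is positive on this set and non-negative on its closure.

In the weakly nice case write $D'=fD$ with $f\in O(\Sigma)$. Apply Claim~\ref{claim:touch} to the function $-\delta(fx,1-y)$, which is negative on $D\times\{0\}$. If the outcome is $(g'',y'')$, take $g'=fg''$ and $y_1=1-y''$.
\end{proof}

Join $(g_0u,y_0)$ to $(g'u,y_1)$ by a path $(e(s),y(s))$, $s\in[0,1]$, in $M$. By (S2) there is a path $g_s$ in $O(\Sigma)$ starting at $g_0$ with $g_su=e(s)$. Define
\[
\psi(x,s)=\delta(g_sx,y(s)).
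\]
Property (i) holds because the path stays in $M$, and (iii) holds because $|\phi|<\epsilon$ on $M$. The inequality at $s=0$ in (ii) is \eqref{equation:start}. The inequality at $s=1$ is Claim~\ref{claim:end}, where in the weakly nice case we take $h_1=g_1^{-1}g'$; this fixes $u$ since $g_1u=e(1)=g'u$.

Lemma~\ref{lemma:pinning} is proved, and with it Theorems~\ref{theorem:main} and~\ref{theorem:tower}.

\section{Appendix: Simplices of prescribed size}
\label{section:size}

A round sphere shows that the size of the simplex in Theorem~\ref{theorem:main} cannot be prescribed. It can once we give up one vertex, and the round sphere shows that the following bound is sharp.

\begin{theorem}
Let $U$ and $R$ be as in Theorem~\ref{theorem:main}. Every tower $(v_0,\ldots,v_m)$ with $1\le m\le n-1$ and circumradius at most $R$ has a congruent copy in $\partial U$.
\end{theorem}

\begin{proof}
Let $B\subseteq\overline U$ be a closed ball of radius $R$, and let $Q$ be a closed ball containing $\overline U$ in its interior. Apply Lemma~\ref{lemma:separation} to the signed distance $F$ on $Q$, with $A_0=B$ and $A_1=\partial Q$. Extend $\delta$ to $\mathbb R^n$ so that it is positive outside $Q$, and let $M$ be its zero set.

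Translate $B$ until it first meets $M$, and do the same with a ball of radius $R$ coming from far away. We obtain balls $B_0,B_1$ with $\delta\le0$ on $B_0$ and $\delta\ge0$ on $B_1$, and points $a_j\in\partial B_j\cap M$. Join $a_0$ to $a_1$ by a path $a(y)$ in $M$.

The assumptions on the tower allow us to place a congruent copy of it on $\partial B_0$ with $v_0=a_0$. Let $\Sigma$ be the $(n-1)$-sphere around $a_0$ through $v_1,\ldots,v_m$, and put $\phi(x,y)=\delta(a(y)+x-a_0)$. Then $\phi(\cdot,0)\le0$ on $D=\Sigma\cap B_0$, and $\phi(\cdot,1)\ge0$ on the congruent set $\Sigma\cap(B_1-a_1+a_0)$.

For $m=1$ the function $\phi$ has a zero by connectedness. For $m\ge2$ the set $D$ is a cap, and the weakly nice case of Theorem~\ref{theorem:sphere} applies to $(v_1,\ldots,v_m)$. Either way $M$ contains a congruent copy of the tower. Since $M$ lies within $\epsilon$ of the compact set $\partial U$, we may pass to the limit.
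\end{proof}

We also obtain a statement in the spirit of Fenn's table theorem \cite{fenn1970}.

\begin{theorem}
Let $n\ge 2$, let $f:\mathbb R^n\to[0,\infty)$ be continuous with compact support, and let $f\ge c>0$ on a closed ball $B$. Then every tower $(v_0,\ldots,v_n)$ inscribed in $\partial B$ has a congruent copy on which $f$ takes a single value, and this value is at least $c$.
\end{theorem}

\begin{proof}
Center $B$ at the origin, and let $\Sigma\subset\mathbb R^n\times\mathbb R$ be the sphere of large radius $r$ around the origin. Define a continuous function $f_r$ on $\Sigma$ by $f_r(x,z)=f(x)$ for $z\ge0$ and $f_r=0$ for $z\le0$. The part $D$ of the upper hemisphere over $B$ is a cap whose rim carries a translate of the tower. The function $\phi(p,y)=c+y\max f-f_r(p)$ is nice over $D$.

By Theorem~\ref{theorem:sphere}, $f_r$ is constant and at least $c$ on a congruent copy of the tower in $\Sigma$. This copy lies in the upper hemisphere over the support of $f$, so the last coordinates of its points differ by $O(1/r)$. As $r\to\infty$, a subsequence of the projections to $\mathbb R^n$ converges to the required copy.
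\end{proof}

\section{Appendix: A weaker result for arbitrary metrics}
\label{section:metrics}

The \emph{topological Borsuk number} of $\mathbb R^n$ is the least $b$ such that, in some metric inducing the standard topology, every compact set of positive diameter splits into $b$ parts of smaller diameter. Soibelman \cite{soibelman2002} asked whether it is at least $n+1$, and proved the lower bound $3$ for $n\ge2$ by finding three equidistant points. The configurations found later in \cite{bz2009,angel2017} do not improve this bound, and we know of no improvement in any dimension. We cannot reach $n+1$, but we can prove the following.

\begin{theorem}
For $n\ge5$, every metric $\rho$ on $\mathbb R^n$ inducing the standard topology has five distinct points at equal pairwise distances. Hence the topological Borsuk number of $\mathbb R^n$ is at least $5$.
\end{theorem}

As in the case $m=2p^k$ of \cite{aak2018}, we solve all equations but one modulo an odd prime, and get the last one from a symmetry that changes its sign. The cup product step was suggested by the generalized Sullivan conjecture on homotopy fixed points, which the proof does not use.

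\begin{proof}
We may assume $n=5$. Let $S$ be the unit sphere in the space of tuples $(x_i)_{i\in\mathbb Z/5}$ of points of $\mathbb R^5$ with zero sum. The group $G=\mathbb Z/5$ acts freely on $S$ by shifting the indices, and $X=S/G$ is a $19$-dimensional lens space. All cohomology is taken modulo $5$. If $w$ generates $H^2(X)$, then $w^4$ generates $H^8(X)$ and $w^8\ne0$, see \cite[Example~3.41]{hatcher2002}.

The ten pairs of indices consist of five \emph{sides} $\{i,i+1\}$ and five \emph{diagonals} $\{i,i+2\}$. Let $V$ be the space of real functions on the pairs, modulo those that are constant on the sides and constant on the diagonals. As a representation of $G$ it is a sum of four non-trivial complex lines. So the oriented bundle $(S\times V)/G\to X$ has Euler class $e$ equal to a non-zero multiple of $w^4$.

The distances $\rho(x_i,x_j)$ define a section $\tau$ of this bundle. On its zero set $Z$ all sides have a common length $\ell_1$ and all diagonals have a common length $\ell_2$. If $\ell_1=\ell_2$ somewhere, we are done: the common value is positive because the $x_i$ do not all coincide. Otherwise $Z$ is the disjoint union of the closed sets $Z_+=\{\ell_1>\ell_2\}$ and $Z_-=\{\ell_1<\ell_2\}$. The pullback of the Thom class by $\tau$ lies in
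\[
H^8(X,X\setminus Z)=H^8(X,X\setminus Z_+)\oplus H^8(X,X\setminus Z_-).
\]
Let $e_+,e_-\in H^8(X)$ be the images of its two components, so that $e=e_++e_-$. The product $e_+e_-$ vanishes, because the open sets $X\setminus Z_+$ and $X\setminus Z_-$ cover $X$. Both classes are multiples of $w^4$ and $w^8\ne0$, so one of them is zero.

The permutation $i\mapsto2i$ normalizes $G$ and exchanges sides with diagonals. It induces a homeomorphism $\sigma$ of $X$, covered by a bundle automorphism that preserves $\tau$, and $\sigma$ exchanges $Z_+$ with $Z_-$. Therefore $\sigma^*e_+=\pm e_-$, and both classes are zero. This contradicts $e\ne0$.
\end{proof}

\section{Appendix: Difficulty of inscribing an arbitrary simplex}
\label{section:shapes}

For $n\ge3$ we do not know whether $\partial U$ always contains a similar copy of every non-degenerate $n$-simplex. Our induction needs all the remaining vertices to move on one sphere, so that one multivalued function serves all of them. This is exactly the definition of a tower.

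Some restriction on the shape is necessary in Theorem~\ref{theorem:tower}. Let $U$ be the open unit ball with one closed radius removed. The center $a$ belongs to $\partial U$ and is touched by a ball with interior in $U$. A non-degenerate inscribed simplex with vertex $a$ has at most one more vertex on the removed radius, so at least $n-1$ of its edges at $a$ have length $1$. For $n\ge3$ this excludes every simplex with pairwise distinct edge lengths.

On the other hand, a standard homotopy argument handles every shape once the boundary is nearly flat at a single place and scale.

\begin{claim}
For every non-degenerate simplex $v_0,\ldots,v_n\in\mathbb R^n$, $n\ge2$, there is $\eta>0$ with the following property. Let $U$ be bounded and open, $a\in\partial U$, $r>0$, and $|\nu|=1$. Assume that a point $x$ with $|x-a|\le r$ lies in $U$ when $\langle x-a,\nu\rangle<-\eta r$, and lies outside $\overline U$ when $\langle x-a,\nu\rangle>\eta r$. Then $\partial U$ contains a similar copy of $v_0,\ldots,v_n$.
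\end{claim}

\begin{proof}
Normalize so that $v_0=0$ and $|v_i|\le1$, and take $0<\eta<\min_{|z|=1}\max_i|\langle v_i,z\rangle|$. With $F$ the signed distance to $\partial U$, consider the maps $SO(n)\to\mathbb R^n$ given by
\[
\Psi_\lambda(g)=\bigl(F(a+\lambda gv_i)\bigr)_{i=1}^n,\qquad T(g)=\bigl(\langle gv_i,\nu\rangle\bigr)_{i=1}^n.
\]
For each $g$ some coordinate has the same non-zero sign in $\Psi_r(g)$ and in $T(g)$, so $\Psi_r$ and $T$ are homotopic in $\mathbb R^n\setminus\{0\}$. For large $\lambda$ all coordinates of $\Psi_\lambda$ are positive. If no $\Psi_\lambda$ with $\lambda\ge r$ had a zero, then $T$ would be null-homotopic in $\mathbb R^n\setminus\{0\}$.

Up to a linear isomorphism, $T$ is the bundle projection $g\mapsto g^{-1}\nu$ onto $S^{n-1}$. Lifting a null-homotopy would deform the identity of the closed manifold $SO(n)$ into a single fiber, which is impossible since the identity has degree one.
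\end{proof}

Thus the question for arbitrary shapes remains open only for boundaries that stay uniformly far from flat at all points and all scales.

\end{document}
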